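\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Id}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\newcommand{\pf}{\medskip\noindent{\it Proof:} }

\begin{document}

\begin{center}
{\Large\bf Sharp regularity for the continuity of the measure of the spectrum
of discrete quasiperiodic operators}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\noindent{\bf Abstract.}
We consider the operators
$(H_{\alpha,\theta}\psi)(n)=\psi(n-1)+\psi(n+1)+f(\alpha n+\theta)\psi(n)$
with $f$ real and of period 1. If $f\in C^{1+\kappa}$, $\kappa>0$, we prove that
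the measure of the spectrum is continuous in the frequency at every irrational
$\alpha$. The approximating frequencies are arbitrary, and nothing is assumed
about the Lyapunov exponent. The regularity is optimal on the H\"older scale: for
every irrational $\alpha$ the statement fails for some $f\in C^1$. Where the
Lyapunov exponent is positive, continuity holds for H\"older $f$ with any exponent.

\section{Introduction}

Let $f$ be a real continuous function of period 1, and let $H_{\alpha,\theta}$
act on $l^2(\Z)$ by
\begin{equation}\label{H}
(H_{\alpha,\theta}\psi)(n)=\psi(n-1)+\psi(n+1)+f(\alpha n+\theta)\psi(n).
\end{equation}
We write $S(\alpha)$, or $S(\alpha,f)$, for the union over $\theta$ of the spectra
$\sigma(H_{\alpha,\theta})$. When $\alpha$ is irrational all these spectra coincide.
Lebesgue measure is denoted by $|\cdot|$. The set $S(\alpha)$ is continuous in the
Hausdorff metric, but its measure can jump at rational $\alpha$ \cite{AMS}. Our
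question is for which $f$ the measure is continuous at irrational $\alpha$.

Most earlier work concerns the canonical (continued fraction) approximants
$p_n/q_n$ of $\alpha$. For Lipschitz $f$, the H\"older-$1/2$ continuity of the
spectrum \cite{AMS} allowed Last \cite{Last} to treat frequencies with unbounded
partial quotients. Jitomirskaya and Krasovsky \cite{JK} proved that
$|S(p_n/q_n)|\to|S(\alpha)|$ for analytic $f$ whose Lyapunov exponent is positive
at almost every energy. Jitomirskaya and Marx \cite{JMarx} removed the positivity
assumption for analytic $f$, and Zhao \cite{Zhao} obtained a version for $f\in C^k$
with $k$ large. Jitomirskaya and Mavi \cite{JMavi} kept positivity and lowered the
regularity to H\"older continuity with exponent above $1/2$. They asked whether
$1/2$ is sharp, expecting that it is, and what regularity is needed without
positivity.

Less is known about arbitrary approximants. Continuity within a fixed Diophantine
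class, for analytic $f$, was announced by Avila and Krikorian (see
\cite[Section 1.2]{JMarx}). Recently Jitomirskaya, Li and Shao \cite{JLS} proved
that for analytic $f$ the \emph{intersection} over $\theta$ of the absolutely
continuous spectra is continuous in measure at every frequency.

The transfer-matrices and the Lyapunov exponent of (\ref{H}) are
\[
A(\theta)=\begin{pmatrix}E-f(\theta)&-1\\1&0\end{pmatrix},\qquad
T_n(\theta)=A(\theta+(n-1)\alpha)\cdots A(\theta),
\]
\begin{equation}\label{gamma}
\gamma(E,\alpha)=\inf_n\frac1n\int_0^1\ln\|T_n(\theta)\|\,d\theta .
\end{equation}
For irrational $\alpha$ put $Z(\alpha)=Z(\alpha,f)=\{E:\gamma(E,\alpha)=0\}$. This
subset of $S(\alpha)$ is an essential support of the absolutely continuous spectrum.
For $0<\kappa\le1$, we write $f\in C^\kappa$ if $f$ is H\"older with exponent
$\kappa$, and $f\in C^{1+\kappa}$ if $f'\in C^\kappa$. We prove the following.

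\head{Theorem 1.} {\it Let $f\in C^{1+\kappa}$, $\kappa>0$, and let $\alpha$ be
irrational. Then
\begin{equation}\label{main}
\lim_{\beta\to\alpha}|S(\beta)\,\triangle\,S(\alpha)|=0,
\end{equation}
where $\beta$ runs over all real numbers. In particular $|S(\beta)|\to|S(\alpha)|$.
Moreover, $|Z(\beta)\,\triangle\,Z(\alpha)|\to0$ as $\beta\to\alpha$ through
irrationals.}

\head{Theorem 2.} {\it Let $f\in C^\kappa$, $\kappa>0$, and let $\alpha$ be
irrational. Then
\[
\lim_{\beta\to\alpha}\big|(S(\beta)\,\triangle\,S(\alpha))\setminus Z(\alpha)\big|=0 .
\]
In particular, (\ref{main}) holds if $\gamma(E,\alpha)>0$ for Lebesgue a.e.\ $E$.}

\head{Theorem 3.} {\it For every irrational $\alpha$ there is $f\in C^1$, of
arbitrarily small $C^1$ norm, such that
$\liminf_{\beta\to\alpha}|S(\beta)|<|S(\alpha)|$.}

\head{Remarks.}
\begin{enumerate}
\item Theorem 2 has the hypothesis of \cite{JK} on the Lyapunov exponent, with
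analyticity replaced by any H\"older condition and $p_n/q_n$ by any sequence. For
convergence in measure it shows that the exponent $1/2$ of \cite{JMavi} is not a
threshold. (The convergence in \cite{JMarx,JMavi} is pointwise a.e., along
particular sequences.)
\item The potential may vary too. We prove Theorems 1 and 2 with $S(\beta,g)$ and
$Z(\beta,g)$ in place of $S(\beta)$ and $Z(\beta)$, where $g\to f$ uniformly and $g$
stays bounded in $C^{1+\kappa}$, respectively in $C^\kappa$.
\item Along the canonical approximants, (\ref{main}) holds for every $f\in C^1$; see
Section 5. So Theorem 3 reflects a real difference between canonical and general
approximants.
\item We do not decide whether $C^1$ can be lowered to a H\"older condition in
Remark 3, nor whether mere continuity of $f$ suffices in Theorem 2.
\end{enumerate}

Section 2 collects elementary tools. In Section 3 we treat positive Lyapunov
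exponent. As in \cite{JK,JMavi}, we find large transfer-matrices along every orbit
with the help of a uniform upper bound. We use them to control gap labels rather
than to build approximate eigenvectors. Section 4 treats zero Lyapunov exponent by
an induction on scales. Its initial step is a form of the convergence of
renormalization of Avila and Krikorian \cite{AK,AK2}. The induction combines ideas
of Avila, Fayad and Krikorian \cite{AFK} with analytic smoothing as in \cite{Ze}.
A related local result, for all irrational frequencies and finite smoothness, is
due to Argentieri and Fayad \cite{AF}. Theorems 1 and 2 are proved in Section 5, and
Theorem 3 in Section 6.

\section{Transfer-matrices and periodic operators}

Standard facts quoted without proof can be found in \cite{DF}. We denote by $\Id$
the identity matrix and by $R_\phi=e^{\phi J}$, $\phi\in\C$, the rotation by $\phi$,
where $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. The convergents
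of an irrational $\beta$ satisfy $q_{n+2}\ge2q_n$, and both $\beta$ and all later
convergents lie within $1/(q_nq_{n+1})$ of $p_n/q_n$.

Let $\omega_f$ be the modulus of continuity of $f$. For $N\ge2$ and $E\in S(\beta,f)$,
\begin{equation}\label{haus}
\dist(E,S(\beta',g))\le 2N^{-1/2}+\omega_f(N|\beta-\beta'|)+\|f-g\|_\infty .
\end{equation}
This is a crude form of the estimate in \cite{AMS}. Restrict an approximate
eigenvector to an interval of $N$ sites. On averaging over the intervals one finds a
restriction whose relative error has grown by at most $2N^{-1/2}$. Then choose the
phase for $\beta'$ so that the two orbits agree at one site of the interval. Since
the sets $S$ are compact, (\ref{haus}) gives, for every real $\beta$,
\begin{equation}\label{usc}
|S(\beta',g)\setminus S(\beta,f)|\to0\quad\text{as }\beta'\to\beta,\
\|g-f\|_\infty\to0 .
\end{equation}

For a complex sequence $V$, let $T_n[V]$ be the $n$-step transfer-matrix with
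potential $V_0,\dots,V_{n-1}$. Given $U_0\in SL(2,\C)$, set $U_j=T_j[V]U_0$ and
$W_j=U_j^{-1}\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)U_j$, so that
$\|W_j\|\le\|U_j\|^2$. For any sequence $\epsilon$,
\begin{equation}\label{pert}
T_n[V+\epsilon]\,U_0=U_n\Pi_n,\qquad
\Pi_n=(\Id+\epsilon_{n-1}W_{n-1})\cdots(\Id+\epsilon_0W_0).
\end{equation}
Such products are compared as follows. If $\sum_{j<N}(\|X_j\|+\|X_j^0\|)\le\Lambda$,
then
\begin{equation}\label{prod}
\max_{n\le N}\Big\|\prod_{j<n}(\Id+X_j)-\prod_{j<n}(\Id+X_j^0)\Big\|
\le C(\Lambda)\max_{n\le N}\Big\|\sum_{j<n}(X_j-X_j^0)\Big\|.
\end{equation}
Indeed, the difference equals $\sum_jP_j(X_j-X_j^0)P_j'$, where the partial products
$P_j$, $P_j'$ have norms and total variations in $j$ bounded in terms of $\Lambda$.
Summation by parts gives (\ref{prod}).

For real potentials we also use the action on lines, parametrized by their angle in
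$\R/\pi\Z$. The matrix $A$ is the rotation by $\pi/2$ followed by a shear. Lifting the
shear so that it fixes $\pi\Z$, we get an increasing map $\widetilde A:\R\to\R$ with
\begin{equation}\label{lift}
-\pi/2<\widetilde A(x)-x<3\pi/2 ,
\end{equation}
and by composition we get lifts $\widetilde T_n$. They are nonincreasing in each
$E-V_j$, and $\partial_E\widetilde T_n<0$ for $n\ge2$. Any displacement
$\widetilde T_n(x)-x$ differs from the translation number of $\widetilde T_n$ by less
than $\pi$. For periodic and quasiperiodic potentials, the rotation number
$\lim\widetilde T_n(x)/n\in[0,\pi]$ is nonincreasing in $E$, and it is locally
constant exactly off the spectrum.

A real $q$-periodic potential has bands $[E_j^-,E_j^+]$, $j=1,\dots,q$, numbered from
the left, each of length at most $2\pi/q$. Their union is the set where the
discriminant $\Delta(E)=\tr T_q$ lies in $[-2,2]$. Off the bands, the translation
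number of $\widetilde T_q$ is $\pi$ times the number of bands above $E$.

\head{Lemma 1.} (Two estimates of measure) {\it Consider any real $q$-periodic
potential.

(a) For a bounded interval $I$ and $0<\lambda\le1$, we have
$|\{E\in I:|\Delta(E)^2-4|\le\lambda\}|\le C_I\lambda^{1/4}$, where $C_I$ depends only
on $I$.

(b) The set of $E$ in the spectrum for which the transfer-matrix between some two
sites has norm at least $\Lambda$ has measure at most $4\pi q/\Lambda$.}

\pf (a) In the upper half-plane $\Delta$ omits $[-2,2]$, so $G=\Delta^2/(\Delta^2-4)$
omits $(-\infty,0]$. Hence $\re G^{1/4}$ is harmonic there and is at least
$|G|^{1/4}/\sqrt2$. As $\Delta$ is monic with real zeros, $|\Delta(3i)|\ge3$ and
$|G(3i)|\le2$. The Poisson integral at $3i$ then gives $\int_I|G|^{1/4}dE\le C_I$.
On the set in question $|G|\ge3/\lambda$.

(b) This type of bound goes back to \cite{Last}. Inside a band, take the Floquet
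solution with $\im(\psi(0)\overline{\psi(-1)})=1$. Its imaginary and real parts form a
fundamental matrix of determinant 1. So every transfer-matrix has norm at most
$2\sum_{j<q}|\psi(j)|^2$. The spectral measure of the site $j$ has density
$|\psi(j)|^2/2\pi$, so this bound has integral $4\pi q$ over the spectrum.\qed

For rational $r=p/q$ in lowest terms, the discriminant $\Delta_r(\theta,E)$ of
$H_{r,\theta}$ is $1/q$-periodic in $\theta$. Put
\[
Y(r)=Y(r,f)=\{E:\max_\theta|\Delta_r(\theta,E)|<2\}\subset S(r).
\]
Let $r_n$ be rationals and $X$ a bounded Borel set. Suppose that for each $E\in X$
there are real $\Theta_n$ with
\begin{equation}\label{flat}
\max_\theta|\Delta_{r_n}(\theta,E)-2\cos\Theta_n|\to0 .
\end{equation}
Then $|X\setminus Y(r_n)|\to0$. Indeed, for any $\lambda>0$ and $n\ge n(E,\lambda)$,
$E\notin Y(r_n)$ implies $|\Delta_{r_n}(0,E)^2-4|\le\lambda$, and Lemma 1(a) applies.

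\section{Continuity of the spectrum: positive Lyapunov exponent}

In this section $\beta$ is irrational and $|f(x)-f(y)|\le F|x-y|^\kappa$. Fix
$\gamma_0>0$ and $C_0\ge1$, and set
\begin{equation}\label{const}
a=20/\kappa,\qquad a'=3a+1,\qquad \eps=\kappa\gamma_0/(2a').
\end{equation}
Let $X$ be the set of energies for which
\begin{equation}\label{X}
\gamma(E,\beta)\ge\gamma_0,\qquad
\|T_n(\theta)\|\le C_0e^{n(\gamma(E,\beta)+\eps)}\quad\text{for all }n,\theta .
\end{equation}
Throughout, $p/q$ is a convergent of $\beta$ and $Q$ is the next denominator. We assume
$q\ge q_*$, where $q_*$ is large and depends only on $\kappa,F,\gamma_0,C_0$.

\head{Lemma 2.} (A stable large transfer-matrix) {\it For each $E\in X$ there are a
phase $\theta_0$, a unit vector $v$ and an integer $\ell\le q$ such that
$\|T_\ell[V]v\|\ge q^{a'}/2$ whenever
$|V_j-f(\theta_0+j\beta)|\le F(2/q)^\kappa$ for $0\le j<\ell$.}

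\pf Take $\ell=\lceil a'\gamma_0^{-1}\ln q\rceil$ and write $\gamma=\gamma(E,\beta)$.
By (\ref{gamma}) there are $\theta_0$ and $v$ with
$\|T_\ell(\theta_0)v\|\ge e^{\ell\gamma}\ge q^{a'}$. Expand $T_\ell[V]$ in powers of the
perturbation and apply (\ref{X}) to the unperturbed blocks:
\[
\|T_\ell[V]-T_\ell(\theta_0)\|\le
C_0e^{\ell(\gamma+\eps)}\big((1+C_0F(2/q)^\kappa)^\ell-1\big).
\]
Since $e^{\ell\eps}=O(q^{\kappa/2})$, this is
$e^{\ell\gamma}O(q^{-\kappa/2}\ln q)\le e^{\ell\gamma}/2$.\qed

Now let $E\notin S(\beta)$. The vectors $(\psi(0),\psi(-1))$ of the solutions of
$H_{\beta,\theta}\psi=E\psi$ which are square summable at $+\infty$ form a line
$s(\theta)$. It is continuous in $\theta$ and invariant under $A$. If such a vector has
norm 1, then $(H_{\beta,\theta}-E)(\chi_{[0,\infty)}\psi)$ has norm 1. Therefore
\begin{equation}\label{decay}
\sum_{n\ge0}|\psi(n)|^2\le\dist(E,S(\beta))^{-2}.
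\end{equation}
A continuous lift $\widetilde s:\R\to\R$ satisfies
\begin{equation}\label{label}
\widetilde s(\theta+1)=\widetilde s(\theta)+k\pi,\qquad
\widetilde A(\theta)(\widetilde s(\theta))=\widetilde s(\theta+\beta)+m\pi
\end{equation}
with integers $k,m$. The rotation number is $\pi(k\beta+m)$; this is the gap labelling
of Johnson and Moser \cite{JMo}. In particular, different components of
$\R\setminus S(\beta)$ have different pairs $(k,m)$, and each $k$ occurs at most twice.

\head{Lemma 3.} (Labels of gaps that are not too small) {\it Let
$\dist(E,S(\beta))\ge Q^{-3}$.

(a) If $Q\le q^a$ and $E\in X$, then $|k|\le q^2$.

(b) If $Q>q^a$ and $\dist(E,\sigma(H_{p/q,\theta_*}))\ge2q^{-3}$, then exactly $kp+mq$
bands of $H_{p/q,\theta_*}$ lie above $E$.}

\pf (a) Let $I=[\theta_0-2/q,\theta_0+2/q]$. Since $q^{a'}/2>Q^3$, Lemma 2 and
(\ref{decay}) show that $v\notin s(\theta)$ for $\theta\in I$. So $\widetilde s$
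oscillates by less than $\pi$ on $I$. By (\ref{lift}) and (\ref{label}), it oscillates
by at most $(2j+1)\pi$ on $I+j\beta$. For $0\le j<q$ the interval $I+j\beta$ contains
$\theta_0+jp/q+[0,1/q]$, and these intervals tile the circle. Hence
$|k|\le\sum_{j<q}(2j+1)=q^2$.

(b) Put $d=q^{-3}$, $N=\lceil Q^{1/2}\rceil$ and $I=[\theta_*-2/Q,\theta_*+2/Q]$. For
$\theta\in I$ and $0\le n\le N$,
\begin{equation}\label{close}
|f(\theta+n\beta)-f(\theta_*+np/q)|\le F(4Q^{-1/2})^\kappa<d .
\end{equation}
Let $v$ be a unit initial vector of the solution of $H_{p/q,\theta_*}\psi=E\psi$ which
decays at $-\infty$. We claim that $v\notin s(\theta)$ for $\theta\in I$.

Suppose that $v\in s(\theta)$. Let $H'$ have the potential of $H_{\beta,\theta}$ on
$[0,N]$ and that of $H_{p/q,\theta_*}$ elsewhere. Then $\dist(E,\sigma(H'))\ge d$. Let
$\psi$ solve $H'\psi=E\psi$ with initial vector $v$, and put
$\mu_n=\sum_{j\le n}|\psi(j)|^2<\infty$. Applying $H'-E$ to $\chi_{(-\infty,n]}\psi$, we
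get
\[
d^2\mu_n\le|\psi(n)|^2+|\psi(n+1)|^2=\mu_{n+1}-\mu_{n-1}.
\]
As $\mu_0\ge1$, it follows that $\mu_N-\mu_0\ge(1+d^2)^{\lfloor N/2\rfloor}-1$. But
$\mu_N-\mu_0\le Q^6$ by (\ref{decay}), while $d^2N\ge Q^{1/5}$. This contradiction
proves the claim.

Thus $\widetilde s$ oscillates by less than $\pi$ on $I$. With $x=\widetilde s(\theta_*)$,
(\ref{label}) gives for the frequency $\beta$
\[
\widetilde T_{2q}(\theta_*)(x)=\widetilde s(\theta_*+2(q\beta-p))+2\pi(kp+mq).
\]
So the displacement of $x$ differs from $2\pi(kp+mq)$ by less than $\pi$. By
(\ref{close}) and monotonicity, it lies between the $2q$-step displacements for
$H_{p/q,\theta_*}$ at the energies $E\pm d$. Both of these differ from $2\pi j$ by less
than $\pi$, where $j$ is the number of bands above $E$. Hence $j=kp+mq$.\qed

These lemmas give an estimate which is uniform in the frequency.

\head{Theorem 4.} {\it There is an absolute constant $C$ such that, for every
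denominator $q\ge q_*$ of a convergent of $\beta$,}
\[
|\{E\in X:\ 0<\dist(E,S(\beta))<q^{-3}\}|\le C/q .
\]

\pf Since $q_{n+2}\ge2q_n$, it suffices to bound by $C/q$ the measure of
\[
X_q=\{E\in X:\ Q^{-3}\le\dist(E,S(\beta))<q^{-3}\}.
\]
If $Q\le q^a$, then by Lemma 3(a) the set $X_q$ meets at most $4q^2+2$ components of
$\R\setminus S(\beta)$. Each contributes at most $2q^{-3}$, which gives the bound.

Let $Q>q^a$. Write $d=q^{-3}$ and $\sigma_\theta=\sigma(H_{p/q,\theta})$. Every orbit of
$p/q$ passes within $1/q$ of the phase $\theta_0$ of Lemma 2, and then stays within $2/q$
of the $\beta$-orbit of $\theta_0$ for $\ell$ steps. By Lemmas 2 and 1(b),
$|X\cap\sigma_\theta|\le8\pi q^{1-a'}$ for every $\theta$. So the points of $X$ within
$2d$ of $\sigma_\theta$ have measure at most $Cq^{-2}$.

Let $\theta_j^-$ minimize $E_j^-(\theta)$ and let $\theta_j^+$ maximize $E_j^+(\theta)$.
It remains to show that each $E\in X_q$ is within $2d$ of one of the $2q$ sets
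$\sigma_{\theta_j^\pm}$. Suppose not. By (\ref{haus}) with $N=\lceil Q^{1/2}\rceil$,
$E$ is at distance less than $2d$ from
\[
S(p/q)=\bigcup_j[E_j^-(\theta_j^-),E_j^+(\theta_j^+)].
\]
As $E$ is not that close to the endpoints, it lies inside one of these intervals. Then
$E$ is above the $j$-th band at the phase $\theta_j^-$ and below it at the phase
$\theta_j^+$. This contradicts Lemma 3(b).\qed

\section{Continuity of the spectrum: zero Lyapunov exponent}

Let $f\in C^{1+\kappa}$ and let $F$ bound the H\"older constant of $f'$. Define the
entire periodic function
\[
f_h(z)=\pi^{-1/2}\int_\R f(hu)e^{-(u-z/h)^2}du .
\]
The kernel reproduces affine functions, also at complex points. So for real $x$ and
complex $t$ with $|t|\le4h$,
\begin{equation}\label{smooth}
|f_h(x+t)-f(x)-tf'(x)|\le CFh^{1+\kappa},\qquad |f_h(x+t)|\le C\|f\|_\infty .
\end{equation}
If $f$ is only $C^1$, the first bound holds with $o(h)$ on the right.

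Let $r=p/q$ be in lowest terms, $L\ge1$ and $h=L^4/q$. We call $E$
\emph{$(r,L)$-regular} for $f$ if there are real $\theta,\Theta$ and matrices
$U_0,\dots,U_q\in SL(2,\R)$ such that
\begin{gather}
\sum_{n=0}^q\|U_n\|^2\le Lq,\qquad \|U_0^{-1}U_q-R_\Theta\|\le L^{-1/2},\label{reg1}\\
\|U_n^{-1}T_n[V^t]U_0-\Id\|\le L^{-1/2}\quad\text{for }0\le n\le q,\ t\in\C,\ |t|\le h,
\label{reg2}
\end{gather}
where $V^t_j=f_h(\theta+t+jr)$. The set of regular energies is closed. In Lemma 4 and
Theorem 5, $L$ exceeds a large $L_*(\kappa)$, and unnamed constants are absolute.

\head{Lemma 4.} (Conjugation to rotations) {\it Let $Fh^\kappa\le L^{-15}$ and let $E$
be $(r,L)$-regular. Suppose that the discriminant $\Delta^h$ for $f_h$ and the frequency
$r$ satisfies
\begin{equation}\label{excl}
|\Delta^h(0,E)^2-4|>L^{-1/4}.
\end{equation}
Let $0<h'\le h/10$, and let $A$ be the one-step matrix for $f_{h'}$. Then there are
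holomorphic 1-periodic functions $B(z)\in SL(2,\C)$ and $\rho(z)$ on $|\im z|<2h'$, real
for real $z$, such that}
\[
A(z)B(z)=B(z+r)R_{\rho(z)},\quad \|B^{-1}B'\|\le\frac Ch,\quad |\rho'|\le L^{-10},\quad
\int_0^1\|B\|^2\le4L .
\]

\pf Every point of the strip has the form $z_0+nr$ mod 1, where $0\le n<q$ and
$z_0=\theta+t_0$ with $|\re t_0|\le1/2q$. Fix such a $z_0$; note that $|t_0|\le h/4$.
Consider the $q$-periodic potentials
\[
V_j(t)=f_{h'}(z_0+jr)+tf'_{h'}(z_0+jr),\qquad |t|\le h/4 .
\]
By (\ref{smooth}) and the Cauchy estimate, $|V_j(t)-V_j^{t_0+t}|\le CFh^{1+\kappa}$.
Since $Lq\,Fh^{1+\kappa}\le L^{-10}$, formula (\ref{pert}) gives
\begin{equation}\label{lin}
U_n^{-1}T_n[V(t)]U_0=\Id+O(L^{-1/2}),\qquad
\tr T_q[V(t)]=\Delta^h(z_0+t)+O(L^{-10}).
\end{equation}
For any holomorphic function of the potential, the $t$-derivative along $V(t)$ at $t=0$
is the $z$-derivative at $z_0$ for the potential $f_{h'}(z+jr)$. So Cauchy estimates on
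the disc $|t|\le h/4$ will bound $z$-derivatives.

We have $U_0^{-1}T_q[V(t)]U_0=R_\Theta+O(L^{-1/2})$, and likewise for $V^t$. By
(\ref{excl}) and the $1/q$-periodicity of $\Delta^h$, $|\sin\Theta|\ge cL^{-1/8}$. Let
matrices act by M\"obius transformations. It follows that the monodromy of $V(t)$ at the
site $n$, $0\le n\le q$, has two simple fixed points
\[
m_\pm^{(n)}=T_n[V(t)]\cdot m_\pm^{(0)}=U_n\cdot(\pm i+O(L^{-3/8})),
\]
one in each half-plane. Write $m_\pm^{(n)}=x\pm iy$. Then $\re y>0$, and we put
\begin{equation}\label{tri}
B^{(n)}=\begin{pmatrix}y^{1/2}&xy^{-1/2}\\0&y^{-1/2}\end{pmatrix},
\qquad\text{so that }B^{(n)}\cdot(\pm i)=m^{(n)}_\pm .
\end{equation}
Let $\widehat U_n\in U_nSO(2)$ be upper triangular with positive diagonal. Then
\begin{equation}\label{frame}
B^{(n)}=\widehat U_n(\Id+O(L^{-3/8})).
\end{equation}

At $t=0$ the fixed points, labelled by their half-planes, depend only on the point
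$z=z_0+nr$ mod 1. So (\ref{tri}) defines a holomorphic periodic function $B_0(z)$ on the
strip, real for real $z$. By (\ref{frame}), (\ref{reg1}) and the Cauchy estimate,
$\|B_0^{-1}B_0'\|\le C/h$ and $\int_0^1\|B_0\|^2\le4L$. The matrix
$B_0(z+r)^{-1}A(z)B_0(z)$ fixes $\pm i$, so it equals $R_{\phi(z)}$. Its lower left entry
is positive for real $z$. Hence $\phi$ can be chosen holomorphic, periodic, and real for
real $z$.

Put $\Phi_n(z)=\sum_{j<n}\phi(z+jr)$. By (\ref{lin}) and (\ref{frame}), the matrices
$(B^{(n)})^{-1}T_n[V(t)]B^{(0)}$ are bounded on the disc. At $t=0$ they equal
$R_{\Phi_n(z_0)}$. Hence $|\Phi_n'(z_0)|\le C/h$ for $n\le q$. Taking differences of these
sums, we get the same bound at the points $z_0+jr$, that is, on the whole strip. Define
\[
\rho=\frac1q\Phi_q,\qquad \chi=-\frac1q\sum_{n<q}\Phi_n,\qquad B=B_0R_\chi .
\]
Then $\chi(z+r)-\chi(z)=\phi(z)-\rho(z)$, which gives the conjugation identity. Also
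$|\chi'|\le C/h$ and $|\im\chi|\le C$, which gives the bounds on $B$.

It remains to estimate $\rho'$. The function $\Delta^h$ is $1/q$-periodic and bounded by 3
for $|\im z|\le3h/4$. By its Fourier expansion, it differs from a constant by
$O(e^{-L^4})$ for $|\im z|\le h/2$. So (\ref{lin}) and the Cauchy estimate bound the
derivative of the discriminant $2\cos q\rho(z)$ of $f_{h'}$ by $CL^{-10}/h$. As
$|\sin q\rho|\ge cL^{-1/8}$ and $qh=L^4$, we obtain $|\rho'|\le L^{-10}$.\qed

Call a convergent $p_n/q_n$ of $\beta$ \emph{$L$-admissible} if some denominator $q_m$
lies in $[Lq_n,L^2q_{n+1}]$. For every $n$ there is an $L$-admissible convergent with
denominator in $[q_n,Lq_n]$. Indeed, if $p_n/q_n$ is not admissible, take the last $m$
with $q_m<Lq_n$. Then $q_{m+1}>L^2q_{n+1}>Lq_m$, so $p_m/q_m$ is admissible.

\head{Theorem 5.} {\it Let $\beta$ be irrational, and let $r=p/q$ be an $L$-admissible
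convergent of $\beta$ with $F(L^4/q)^\kappa\le L^{-15}$. Then $\gamma(E,\beta)=0$ for all
$(r,L)$-regular $E$ in a bounded interval $I$, except for a set of measure at most
$C_IL^{-1/16}$.}

\pf Let $\bar q$ be the denominator following $q$, and let $L'=32L$. By the observation
above, there is an $L'$-admissible convergent $r'=P/Q$ with $Lq\le Q\le L^2L'\bar q$. For
$h'=L'^4/Q$ we have
\begin{equation}\label{scales}
h'/h\le C/L,\qquad Q|r'-r|/h\le C/L,\qquad Qh'L^{-10}\le C/L .
\end{equation}
The first inequality gives $Fh'^\kappa\le L'^{-15}$ if $L_*$ is large.

We claim that an $(r,L)$-regular $E$ satisfying (\ref{excl}) is $(r',L')$-regular. Take
$B$, $\rho$ from Lemma 4. For $|t|\le h'$ and $z_j=t+jr'$,
\[
A(z_j)B(z_j)=B(z_{j+1})\big(\Id+O(|r'-r|/h+h'L^{-10})\big)R_{\rho(jr')}.
\]
The rotations here are real. Put $\Theta_n=\sum_{j<n}\rho(jr')$. By (\ref{scales}), for
$n\le Q$,
\[
A(z_{n-1})\cdots A(z_0)B(t)=B(z_n)R_{\Theta_n}(\Id+O(1/L)).
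\]
Moreover $B(z_n)=B(nr')(\Id+O(1/L))$. So (\ref{reg2}) holds at the new scale, with
$\theta=0$ and $U_n=B(nr')R_{\Theta_n}$. Further, $U_0^{-1}U_Q=R_{\Theta_Q}$. Finally,
$\|B\|^2$ changes by a factor less than 2 on intervals of length $1/Q$, so
$\sum_{n\le Q}\|U_n\|^2\le4Q\int_0^1\|B\|^2\le L'Q$. The claim follows.

Iterate this, with $L_i=32^iL$ and denominators $Q_0=q$, $Q_{i+1}\ge L_iQ_i$. By
Lemma 1(a), the energies violating (\ref{excl}) at some step have measure at most
$\sum_iC_IL_i^{-1/16}$. Any other regular $E$ satisfies the hypotheses of Lemma 4 at every
step. At the step $i$, use the conjugation along a real $\beta$-orbit of length $Q_i$. The
errors add up to $O(L_i^{-4})$. So for the potential $f_{h'}$ and the frequency $\beta$,
\[
\|T_{Q_i}(\theta)\|\le2\|B(\theta)\|\,\|B(\theta+Q_i\beta)\|,\qquad
\int_0^1\ln\|T_{Q_i}(\theta)\|d\theta\le\ln8L_i .
\]
This holds for all small $h'$, and hence for $f$ itself. By (\ref{gamma}),
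$\gamma(E,\beta)\le Q_i^{-1}\ln8L_i\to0$.\qed

To find regular energies we use Kotani's theorem \cite{Si}, in the form used in
\cite{AK}. \emph{For irrational $\alpha$ and a.e.\ $E\in Z(\alpha)$ there is a measurable
1-periodic $B(\theta)\in SL(2,\R)$ such that
\[
M:=\int_0^1\|B\|^2d\theta<\infty,\qquad B(\theta+\alpha)^{-1}A(\theta)B(\theta)\in SO(2).
\]}
Fix such an $E$. Put $\theta_j=\theta+j\alpha$ and $U_j=T_j(\theta)B(\theta)$, and define
$W_j$ as in (\ref{pert}). Note that $U_j\in B(\theta_j)SO(2)$.

\head{Lemma 5.} (Cancellation) {\it If $f\in C^1$, then for a.e.\ $\theta$}
\begin{equation}\label{birk}
\frac1N\sum_{j<N}\|U_j\|^2\to M,\qquad \frac1N\sum_{j<N}f'(\theta_j)W_j\to0 .
\end{equation}

\pf The first limit is the ergodic theorem. Apply the same theorem to the
$SO(2)$-extension of the rotation defined by the conjugated matrices. It shows that the
second average has a limit $\Xi(\theta)$ a.e. This is a real traceless matrix.

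Fix a rational $t$, and take $\epsilon_j=f(\theta_j+t/N)-f(\theta_j)$ in (\ref{pert}).
Comparing with $X_j^0=t\Xi/N$ in (\ref{prod}), we get $\Pi_N\to e^{t\Xi}$ a.e. On the other
hand, $\Pi_N=U_N^{-1}T_N(\theta+t/N)B(\theta)$ is a product of two real rotations and the
matrices
\[
B(\theta_N)^{-1}B(\theta_N+t/N),\qquad B(\theta+t/N)^{-1}B(\theta).
\]
These tend to $\Id$ in measure. So $\|e^{t\Xi}\|=1$ for all rational $t$, and therefore
$\Xi(\theta)=\xi(\theta)J$ a.e.

Fix such a $\theta$ and a positive integer $K$. Let $r=p/q$ run over the convergents of
$\alpha$. For $0\le t\le K/q$ take
\[
\epsilon_j=f(\theta+t+jr)-f(\theta_j)=(t+j(r-\alpha))f'(\theta_j)+o(1/q),\qquad j<q .
\]
The weights $t+j(r-\alpha)$ have size and total variation $O(1/q)$. So summation by parts
and (\ref{prod}), with $X_j^0=(t+j(r-\alpha))\xi J$, give $\Pi_q=R_{\xi qt+c_q}+o(1)$. Here
$c_q$ is real and independent of $t$, and the error is uniform in $t$.

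Hence, as $t$ runs from $0$ to $K/q$, the image of a fixed vector under $\Pi_q$ turns by
$\xi K+o(1)$. Applying the fixed matrix $U_q$ changes this by less than $\pi$. But
$U_q\Pi_qU_0^{-1}$ is the monodromy of $H_{r,\theta+t}$. Its translation numbers at $t=0$ and
$t=K/q$ are equal, so under it a vector turns by less than $2\pi$. Thus $|\xi|K\le3\pi$ for
all $K$, and $\xi=0$.\qed

\head{Lemma 6.} (The initial scale) {\it Let $f\in C^1$, let $E$ be as above, and let $L>M$,
$L\ge1$. For all large $n$, $E$ is $(p_n/q_n,L)$-regular for every continuous $g$ with
$\|g-f\|_\infty\le q_n^{-2}$. Moreover, (\ref{flat}) holds for $f$ with $r_n=p_n/q_n$.}

\pf Write $r=p/q=p_n/q_n$. By Egorov's theorem, (\ref{birk}) is uniform on a set of phases
of positive measure. Also $B(\theta)^{-1}B(\theta+q\alpha)\to\Id$ in measure. So we can choose
$\theta$ in that set, depending on $n$, with $U_0^{-1}U_q=R_{\Theta_n}+o(1)$ for some real
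$\Theta_n$. Uniformly in $N\le q+1$ we then have
\begin{equation}\label{unif}
\sum_{j<N}\|U_j\|^2=MN+o(q),\qquad \sum_{j<N}f'(\theta_j)W_j=o(q).
\end{equation}
This gives (\ref{reg1}). By (\ref{smooth}), for $|t|\le h=L^4/q$ and $j<q$,
\begin{equation}\label{epsj}
\epsilon_j:=g_h(\theta+t+jr)-f(\theta_j)=(t+j(r-\alpha))f'(\theta_j)+o(1/q).
\end{equation}
Therefore $\sum_j|\epsilon_j|\,\|W_j\|=O(1)$. By summation by parts, all partial sums of
$\epsilon_jW_j$ are $o(1)$. Now (\ref{prod}) with $X_j^0=0$ gives $\Pi_N=\Id+o(1)$ for
$N\le q$, which implies (\ref{reg2}).

The same argument applies with $f$ in place of $g_h$ and real $t\in[0,1/q]$. It gives
$\Delta_r(\theta+t,E)=2\cos\Theta_n+o(1)$, and this covers a full period of $\Delta_r$.\qed

In particular, for $f\in C^1$,
\begin{equation}\label{ZY}
|Z(\alpha,f)\setminus Y(p_n/q_n,f)|\to0 .
\end{equation}

\section{Proof of Theorems 1 and 2}

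Let $(\beta,g)\to(\alpha,f)$ as in Remark 2. By (\ref{usc}),
$|S(\beta,g)\setminus S(\alpha,f)|\to0$, so only $S(\alpha,f)\setminus S(\beta,g)$ has to be
estimated. We may take $\beta$ irrational, since by (\ref{usc}) an estimate valid for all
irrationals near $\alpha$ extends to the rationals near $\alpha$. Any given finite set of
convergents of $\alpha$ is shared by all $\beta$ close enough to $\alpha$.

The moments of the density of states measure $dN_{\beta,g}$ are continuous in $(\beta,g)$.
The Thouless formula reads $\gamma(E,\beta,g)=\int\ln|E-x|\,dN_{\beta,g}(x)$, and
$x\mapsto\ln|\cdot-x|$ is continuous with values in $L^1_{\rm loc}$. Hence
\begin{equation}\label{L1}
\gamma(\cdot,\beta,g)\to\gamma(\cdot,\alpha,f)\quad\text{in }L^1_{\rm loc}(dE).
\end{equation}

\medskip\noindent{\it Proof of Theorem 2:}
Write $\gamma(E)=\gamma(E,\alpha,f)$ and fix $\delta>0$. Choose $\gamma_0$ such that
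$|\{E:0<\gamma(E)<2\gamma_0\}|<\delta$, and define $\eps<\gamma_0$ by (\ref{const}). By
Furman's theorem \cite{Fu}, $\frac1n\max_\theta\ln\|T_n(\theta)\|\to\gamma(E)$ for each $E$.
So there is $n_0$ such that
\[
\max_\theta\|T_{n_0}(\theta)\|\le e^{n_0(\gamma(E)+\eps/4)}
\]
for all $E\in S(\alpha,f)$ outside a set of measure $\delta$. For $(\beta,g)$ near
$(\alpha,f)$ the same holds with $\eps/2$ in place of $\eps/4$. By submultiplicativity,
$\|T_n(\theta)\|\le C_0e^{n(\gamma(E)+\eps/2)}$ for all $n$, $\theta$ and these $E$, with $C_0$
independent of $(\beta,g)$. By (\ref{L1}), $\gamma(E,\beta,g)\ge\gamma(E)-\eps/2$ outside
another set of measure $\delta$.

Thus the set $X$ defined by (\ref{X}) for $(\beta,g)$ contains
$S(\alpha,f)\setminus Z(\alpha,f)$ up to measure $3\delta$. Fix a denominator $q\ge q_*$ of a
convergent of $\alpha$ with $1/q<\delta$. For $(\beta,g)$ close enough to $(\alpha,f)$, it is a
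denominator for $\beta$ too. By (\ref{haus}), we may also assume that all of $S(\alpha,f)$ is
at distance less than $q^{-3}$ from $S(\beta,g)$. Theorem 4 now gives
\[
\big|(S(\alpha,f)\setminus Z(\alpha,f))\setminus S(\beta,g)\big|\le(3+C)\delta .
\]
As $\delta$ is arbitrary, the theorem follows.\qed

\medskip\noindent{\it Proof of Theorem 1:}
Let $F$ bound the H\"older constants of all $g'$, and fix $\delta>0$. By Lemma 6 we can choose
$L$ as large as we like, and then a late $L$-admissible convergent $r=p/q$ of $\alpha$, with two
properties. First, $F(L^4/q)^\kappa\le L^{-15}$. Second, all of $Z(\alpha,f)$ outside a set of
measure $\delta$ is $(r,L)$-regular for every $g$ with $\|g-f\|_\infty\le q^{-2}$.

For $\beta$ near $\alpha$, $r$ is an $L$-admissible convergent of $\beta$. So Theorem 5, with
$I\supset S(\alpha,f)$, gives
\[
|Z(\alpha,f)\setminus Z(\beta,g)|\le\delta+C_IL^{-1/16}.
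\]
Hence $|Z(\alpha,f)\setminus Z(\beta,g)|\to0$. Since $Z(\beta,g)\subset S(\beta,g)$, this and
Theorem 2 prove (\ref{main}). Finally, (\ref{L1}) gives
$\int_{Z(\beta,g)}\gamma(E,\alpha,f)\,dE\to0$, so $|Z(\beta,g)\setminus Z(\alpha,f)|\to0$.\qed

Remark 3 follows from Theorem 2 and (\ref{ZY}).

\section{Proof of Theorem 3}

We shall add to $f$ many terms of the form
\[
g_k(\theta)=\frac bk\,w(\theta)\sin2\pi k\theta ,
\]
where $b>0$ and $w$ is a trigonometric polynomial. Each term removes a set of measure of order
$b$ from the spectrum at a frequency close to $\alpha$, and has almost no effect at $\alpha$.
The weights $w$ keep the derivative of the sum small. All trigonometric polynomials below are
real.

\head{Lemma 7.} (The effect at $\alpha$) {\it Let $f,w$ be trigonometric polynomials, and let
$b,\eps>0$. Every infinite arithmetic progression of positive integers contains arbitrarily
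large $k$ such that $|Z(\alpha,\widetilde f)|>|Z(\alpha,f)|-\eps$ for all $\widetilde f$
sufficiently close in $C^2$ to $f+g_k$ or to $f-g_k$.}

\pf Fix a large $L$. Let $r=p/q$ run over the $L$-admissible convergents of $\alpha$, and let
$k$ range over the terms of the progression in $[cq,2cq]$. Consider all $\widetilde f$ within
$C^2$-distance $q^{-2}$ of $f\pm g_k$. They satisfy $\|\widetilde f''\|_\infty\le C_2k$, with
$C_2$ depending only on $f,w,b$. We fix $c<1/2$ so that $2cC_2L^4\le L^{-15}$. Then Theorem 5
applies to $\widetilde f$, with $\kappa=1$ and $\beta=\alpha$.

Let $E\in Z(\alpha,f)$ be as in Lemma 6, with $M<L$. We show that for all but $o(q)$ values of
$k$, the energy $E$ is $(r,L)$-regular for all these $\widetilde f$. Repeat the proof of
Lemma 6. The only new term in (\ref{epsj}) is $\pm(g_k)_h(\theta+t+jr)$. As a function of $j$,
it is a linear combination, with coefficients $O(1/q)$, of the sequences
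$e^{2\pi i(l\pm k)jr}$, $|l|\le\deg w$. In view of (\ref{prod}), it is enough to show that for
each $\eta>0$,
\begin{equation}\label{twist}
\max_{N\le q}\Big\|\sum_{j<N}e^{2\pi i\nu jr}W_j\Big\|\le\eta q
\end{equation}
for all but $o(q)$ residues $\nu$ mod $q$.

By (\ref{unif}), $\max_{j<q}\|W_j\|=o(q)$, and so $\sum_{j<q}\|W_j\|^2=o(q^2)$. For a single $N$,
Parseval's identity shows that the squared norms in (\ref{twist}) have sum $o(q^3)$ over $\nu$.
So the norm exceeds $\eta q/2$ for only $o(q)$ residues. By (\ref{unif}) again, it suffices to
test a bounded number of equally spaced $N$. This proves (\ref{twist}).

Now integrate over $E$. If $L$ and then $q$ are large, there is $k$ for which all of
$Z(\alpha,f)$, outside a set of measure $\eps/2$, is regular for all these $\widetilde f$.
Theorem 5 completes the proof.\qed

For rational $r$, let $D(r)=D(r,f)$ be the open set of $E$ such that, for one of the two signs,
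\[
\min_\theta(\pm\Delta_r(\theta,E))>-2,\qquad \max_\theta(\pm\Delta_r(\theta,E))>2 .
\]
For $r=p/q$ and $pQ\equiv-1$ mod $q$, the number $r_Q=r+1/(qQ)$ is a reduced fraction with
denominator $Q$.

\head{Lemma 8.} (Leaving a rational frequency) {\it Let $f$ be a trigonometric polynomial. As
$Q\to\infty$,

(a) $|Y(r)\setminus Y(r_Q)|\to0$;

(b) $|S(r_Q)\cap D(r)|\to0$, provided $q\ge2$.}

\head{Remark.} Part (a) is essentially a special case of the theorem of \cite{JLS}; we include
a short proof. In (b) we use the classical device of interpolating a slowly varying map by a
flow \cite{Ne}.

\pf (a) Let $E\in Y(r)$ and $\delta=1/(qQ)$. The fixed points of the monodromy give, by
(\ref{tri}), smooth periodic real $B$ and $\phi$ with
$A(\theta)B(\theta)=B(\theta+r)R_{\phi(\theta)}$. The sum of $\phi$ over an $r$-orbit is never in
$\pi\Z$. We look for a smooth symmetric traceless $X(\theta)$ such that
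\[
R_{\phi(\theta)}X(\theta)R_{-\phi(\theta)}-X(\theta+r)
\quad\text{is the symmetric part of}\quad (B^{-1}B')(\theta+r).
\]
Conjugation by $R_\phi$ rotates such matrices by $2\phi$. So this linear system has a unique
solution on each $r$-orbit, and the solution is smooth in $\theta$. For $B_\delta=Be^{\delta X}$
we get
\[
B_\delta(\theta+r_Q)^{-1}A(\theta)B_\delta(\theta)=R_{\phi(\theta)+\delta\phi_1(\theta)}+O(\delta^2)
\]
with a smooth real $\phi_1$. Multiply these relations over an orbit of $r_Q$. Since $\phi$ and
$\phi_1$ are smooth and periodic,
\[
\Delta_{r_Q}(\theta,E)=2\cos\Big(Q\int_0^1(\phi+\delta\phi_1)\Big)+o(1)
\]
uniformly in $\theta$. This is (\ref{flat}), and (a) follows.

(b) Let $M(x)$ and $M_Q(x)$ be the $q$-step transfer-matrices at the phase $x$ for the
frequencies $r$ and $r_Q$. It suffices to consider a small compact interval $I\subset D(r)$. On
it we may fix the sign, and a phase $x_0$ at which $M(x_0)$ is hyperbolic. The estimates below
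are uniform for $E$ in a neighborhood of $I$. Put $\tau=1/Q$. For the frequency $r_Q$,
\[
T_{qQ}(\theta)=M_Q(\theta+(Q-1)\tau)\cdots M_Q(\theta+\tau)M_Q(\theta).
\]
Some $\lfloor Q^{1/2}\rfloor$ cyclically consecutive factors are within $O(Q^{-1/2})$ of $M(x_0)$.
They preserve and expand a common cone, so their product has norm at least $e^{c\sqrt Q}$. By
Lemma 1(b),
\begin{equation}\label{thin}
|\sigma(H_{r_Q,0})\cap I|\to0 .
\end{equation}

We now show that in $I$ the spectrum hardly depends on the phase. Since $\tr(\pm M)>-2$, we can
write $\pm M(x)=e^{X(x)}$. Here $X$ is smooth, periodic, real and traceless, and its eigenvalues
are real or lie in $i(-\pi,\pi)$. Let $\Psi(x',x)$ be the propagator of the equation
\[
\tau\,du/dx=(X(x)+\tau X_1(x))u .
\]
Then, with $X$, $X'$ and $X_1$ evaluated at $x$,
\[
\Psi(x+\tau,x)=e^X\Big(\Id+\tau\int_0^1e^{-tX}(tX'+X_1)e^{tX}dt\Big)+O(\tau^2).
\]
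By the condition on the eigenvalues, the map $X_1\mapsto\int_0^1e^{-tX}X_1e^{tX}dt$ is invertible
on real traceless matrices. So we can choose a smooth periodic $X_1$, independent of $Q$, such
that $\Psi(x+\tau,x)=\pm M_Q(x)+O(\tau^2)$.

Lift $\Psi$ continuously along the flow. Up to a constant multiple of $\pi$, the lift of
$\Psi(x+\tau,x)$ is within $O(\tau^2)$ of $\widetilde M_Q(x)$. As
$\partial_E\widetilde M_Q\le-c<0$, it lies between the maps $\widetilde M_Q(x)$ at the energies
$E\pm\eta$, where $\eta=C\tau^2$. The lifts of $\Psi(\theta+1,\theta)$ for different $\theta$ are
conjugate, so they have the same translation number. Let $\varrho(\theta,E)$ be the translation
number of $\widetilde T_{qQ}(\theta)$. We have found a function $\varrho_0$ such that
\[
\varrho(\theta,E+\eta)\le\varrho_0(E)\le\varrho(\theta,E-\eta)\qquad\text{for all }\theta .
\]
If $\varrho(0,\cdot)$ is constant on $[E-3\eta,E+3\eta]$, then every $\varrho(\theta,\cdot)$ is
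therefore constant on $[E-\eta,E+\eta]$. Hence $S(r_Q)\cap I$ lies within $3\eta$ of the $Q$ bands
of $H_{r_Q,0}$. Since $Q\eta\to0$, (b) follows from (\ref{thin}).\qed

\head{Lemma 9.} (One step of the construction) {\it Let $f,w$ be trigonometric polynomials with
$0\le w\le1$ and $\int_0^1w\ge0.95$. Let $0<b\le0.01$, and let $r$ be rational with
$|Y(r,f)|>3.9$. For every $\eps>0$ there are an integer $k>1/\eps$, a sign, a rational
$\widetilde r$ and a trigonometric polynomial $\widetilde f$ such that}
\begin{gather*}
|\widetilde r-r|<\eps,\qquad \|\widetilde f-f\|_\infty<\eps,\qquad
\|\widetilde f'-f'\mp2\pi b\,w\cos2\pi k\theta\|_\infty<\eps,\\
|Z(\alpha,\widetilde f)|>|Z(\alpha,f)|-\eps,\\
|Y(\widetilde r,\widetilde f)|>|Y(r,f)|-3b,\qquad |S(\widetilde r,\widetilde f)|<|S(r,f)|-b/6 .
\end{gather*}

\pf Take a large $k>\deg w$ given by Lemma 7 for the progression $pk\equiv-1$ mod $q$, where
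$r=p/q$. We work at the frequency $r_k$. By Lemma 8(a), $|Y(r_k,f)|\ge|Y(r,f)|-o(1)$ as
$k\to\infty$. In particular we may assume $|Y(r_k,f)|>3.9$.

The set $Y(r_k,f)$ is the union of the possibly empty intervals
\[
I_j=(\max_\theta E_j^-(\theta),\min_\theta E_j^+(\theta)),\qquad j=1,\dots,k .
\]
As $|I_j|\le2\pi/k$, at least $0.61k$ of them are longer than $3b/k$. Let $G$ be the set of $j$ for
which both $I_j$ and $I_{j+1}$ are longer than $3b/k$. For large $k$, it has at least $k/5$
elements.

Let $\theta_\pm=\pm1/(4k)$. On the orbit of $\theta_\pm$ we have $g_k=\pm bw/k$. The edge $E_j^+$ is
the $j$-th eigenvalue of the periodic or the antiperiodic $k\times k$ matrix, according to the
parity of $k-j$. Adding $bw/k$ to either matrix raises each eigenvalue by an amount in $[0,b/k]$,
and raises the trace by $b\int w\ge0.95b$. So the increments of the $E_j^+$, $j\in G$, add up to at
least $b/5-2\cdot0.05b=b/10$. Subtracting $bw/k$ has the opposite effect, with the same bound.

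Choose the sign $\pm$ so that $\pm\sum_{j\in G}(E_j^+(\theta_+)-E_j^+(\theta_-))\ge0$ for $f$. Then,
for the potential $f\pm g_k$, the ranges of the functions $E_j^+(\theta)$, $j\in G$, have total
length at least $b/5$.

Let $\widetilde f$ be a very small perturbation of $f\pm g_k$ by a trigonometric polynomial. We
choose it so that Lemma 7 applies, the total length above exceeds $0.19b$, and all gaps of
$H_{r_k,0}$ are open. The last requirement can be met for the following reason. The discriminant of
the polynomial $\Delta(E)^2-4$ is a polynomial in the $k$ values of the potential, and it is nonzero
when these values are far apart. For $\widetilde f$ this discriminant is then a nonzero trigonometric
polynomial in $\theta$. So gaps close at only finitely many phases.

From now on, bands refer to $\widetilde f$. For $j\in G$ the intervals $I_j$ and $I_{j+1}$ are still
nonempty. Pick points $e_j\in I_j$ and $e_{j+1}\in I_{j+1}$. The range of $E_j^+$ lies in
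$(e_j,e_{j+1})$, so these ranges are disjoint. On $(e_j,e_{j+1})$ we have
$\pm\Delta_{r_k}(\theta,E)>-2$ for all $\theta$, where the sign is that of $\Delta_{r_k}$ in the
$j$-th gap.

Let $E$ be an interior point of the range of $E_j^+$, and let $\theta_*$ be a boundary point of
$\{\theta:E_j^+(\theta)<E\}$. For all but finitely many $E$, the $j$-th gap is open at $\theta_*$. Then
$E$ lies inside this gap at some nearby phase, and so $E\in D(r_k,\widetilde f)$. Since $E$ is also a
band edge at $\theta_*$, we conclude that
\[
|S(r_k,\widetilde f)\cap D(r_k,\widetilde f)|\ge0.19b .
\]

By (\ref{usc}), $|S(r_k,\widetilde f)|\le|S(r,f)|+o(1)$ as $k\to\infty$. Also
\[
|Y(r_k,\widetilde f)|\ge|Y(r_k,f)|-2k\|\widetilde f-f\|_\infty\ge|Y(r,f)|-2b-o(1).
\]
Fix a large $k$, and put $\widetilde r=r_k+1/(kQ)$ with $Q$ large, as in Lemma 8 for the frequency
$r_k$. That lemma and (\ref{usc}) give the last two inequalities of the statement. The others hold by
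the choice of $k$ and $\widetilde f$.\qed

\medskip\noindent{\it Proof of Theorem 3:}
Let $f$ be a trigonometric polynomial with
\begin{equation}\label{ind}
\|f\|_\infty<10^{-4},\qquad |Z(\alpha,f)|>3.999 .
\end{equation}
We claim that for any $\eta,\eps>0$ there are a rational $\beta$ and a trigonometric polynomial
$\widehat f$, again satisfying (\ref{ind}), such that
\begin{equation}\label{claim}
|\beta-\alpha|<\eps,\quad \|\widehat f-f\|_\infty<\eps,\quad \|\widehat f'-f'\|_\infty<2\eta,\quad
|S(\beta,\widehat f)|<3.996 .
\end{equation}

By (\ref{ZY}), there is a convergent $r$ with $|r-\alpha|<\eps/2$ and $|Y(r,f)|>3.999$. Clearly
$|S(r,f)|<4.0002$. Put $b=0.03/n$ and $\lambda=2\pi b/\eta$, where $n\ge3$ is so large that
$\lambda\le1/2$ and $n\lambda^2\le0.05$. Apply Lemma 9 $n$ times in succession, with very small
errors. At the step $i$ use the weight $w_i=1-u_{i-1}^2$, where
\[
u_0=0,\qquad u_i=u_{i-1}\pm\lambda w_i\cos2\pi k_i\theta ,
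\]
and $k_i$ and the sign are those supplied by the lemma.

We check that the lemma applies at each step. Since $|u|+\lambda(1-u^2)\le1$ for $|u|\le1$, we have
$|u_i|\le1$, and so $0\le w_i\le1$. Taking $k_i>\deg(u_{i-1}w_i)$, we get
$\int u_i^2\le\int u_{i-1}^2+\lambda^2$. Hence $\int w_i\ge1-n\lambda^2\ge0.95$. Finally, the measure of
$Y$ stays above $3.999-3nb>3.9$.

After $n$ steps the measure of $S$ has dropped by at least $nb/6=0.005$. The derivative of the
potential has changed by $\eta u_n$, up to an arbitrarily small error. The frequency, the uniform norm
of the potential and $|Z(\alpha,\cdot)|$ have changed as little as we wish in the directions that
matter for (\ref{ind}) and (\ref{claim}). This proves the claim.

Start from $f_0=0$, for which $Z=[-2,2]$. Apply the claim repeatedly, with $\eta_m=2^{-m}\eta_0$ and
$\eps_m\to0$, to obtain $\beta_m\to\alpha$ and polynomials $f_m$ with $|S(\beta_m,f_m)|<3.996$. By
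(\ref{usc}), we can take the $\eps_m$ to decrease so fast that the limit $f$ of the $f_m$ still satisfies
$|S(\beta_m,f)|\le3.997$ for all $m\ge1$. The $f_m$ converge in $C^1$, and $\|f\|_{C^1}$ is as small as we
wish. On the other hand, (\ref{usc}) and (\ref{ind}) give
\[
|S(\alpha,f)|\ge\limsup_{m\to\infty}|S(\alpha,f_m)|\ge3.999 .
\]
Thus $\liminf_{\beta\to\alpha}|S(\beta,f)|<|S(\alpha,f)|$.\qed

\end{document}
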